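\documentclass[a4paper,oneside,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\AAA{\mathbb{A}}
\newcommand\PP{\mathbb{P}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\EE{\mathbb{E}}
\newcommand\LL{\mathbb{L}}
\newcommand\TT{\mathbb{T}}
\newcommand\un{\mathbf{1}}
\newcommand\OO{\mathcal{O}}
\newcommand\BB{\mathcal{B}}
\newcommand\CC{\mathcal{C}}
\newcommand\Prop{\mathcal{P}}
\newcommand\SH{\mathbf{SH}}
\newcommand\BM{\mathbf{BM}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\Ch{\mathrm{Ch}}
\newcommand\MW{\mathfrak{M}^{\mathrm{MW}}}
\newcommand\ev[1]{\langle #1\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\trdeg}{trdeg}
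\DeclareMathOperator*{\colim}{colim}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[subsection]
\theoremstyle{plain}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{The}[Def]{Theorem}
\newtheorem{Intro}{Theorem}
\theoremstyle{remark}
\newtheorem{Exe}[Def]{Example}
\newtheorem{Par}[Def]{}

\title{Milnor-Witt cycle modules and the integral perverse homotopy heart over a general base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the heart of the perverse homotopy t-structure on the stable motivic homotopy category $\SH(S)$ is the category of Milnor-Witt cycle modules over $S$, with integral coefficients. The base can be any noetherian scheme and, more generally, any quasi-compact quasi-separated scheme with a perversity. It need not be excellent or carry a dimension function. This extends Feld's theorem over perfect fields, and removes the resolution of singularities and the inverted primes from a theorem of D\'eglise, Feld and Jin. We also show that part of the usual data of a cycle module is redundant, and that our condition on the perversity is necessary over a noetherian base.
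\end{abstract}

\noindent\textbf{\textit{MSC---}} 14F42, 14C17, 19D45

\tableofcontents

\section{Introduction}

A cycle module in the sense of Rost \cite{Ros96} is a family of graded groups indexed by fields, with enough operations to attach a complex of Gersten type to every scheme. D\'eglise \cite{Deg11} identified cycle modules over a perfect field $k$ with the homotopy heart of Voevodsky's motives. Morel asked for a quadratic analogue \cite[Remark 2.49]{Mor12}, and Feld supplied it. He defined Milnor-Witt cycle modules \cite{Fel20} and proved that, for $k$ perfect, they form the heart of $\SH(k)$ \cite{Fel21}.

Over a base scheme, Ayoub conjectured that cycle modules describe the heart of his perverse homotopy t-structure \cite{Ayo07}. Bondarko and D\'eglise \cite{BD17} attached such a t-structure to every dimension function, and described it in terms of points under a resolution hypothesis. The closest earlier result is due to D\'eglise, Feld and Jin \cite{DFJ22}. They define homological Milnor-Witt cycle modules over a finite-dimensional noetherian scheme with a dimension function. They identify these with the perverse heart rationally, or in equal characteristic after inverting the exponential characteristic. The theory of these modules is developed further in \cite{DFJ25}. In \cite{DFJ26}, a motivic spectrum is attached to each of them over an excellent base, by making Gysin maps homotopy coherent.

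\subsection{Current work}

We prove the equivalence integrally, and for a much larger class of bases. Dimension functions are replaced by \emph{perversities} (Definition \ref{DefPerv}). On a noetherian scheme, a perversity is any function $\delta:S\to\ZZ$ which decreases strictly under specialization, so one always exists. Perversities also exist on valuation rings of finite rank, and on all schemes integral over a finite-dimensional noetherian scheme, such as absolute integral closures.

\begin{Intro}[Theorems \ref{ThmT} and \ref{ThmMain}]\label{IntroMain}
Let $S$ be a quasi-compact quasi-separated scheme with a perversity $\delta$. Both halves of the $\delta$-homotopy t-structure on $\SH(S)$ are detected on points, and there is an equivalence
\[
\SH(S)^{\heartsuit}\simeq \MW_{S,\delta}
\]
between its heart and the category of Milnor-Witt cycle modules over $(S,\delta)$.
\end{Intro}

When the space of $S$ is noetherian, an object of $\MW_{S,\delta}$ is a family of groups $M_n(K)$ indexed by fields. It comes with corestrictions, residues and maps $M_n(K)\to M_n(K(t))$, subject to five rules (Proposition \ref{PropFields}). For other bases, direct sums over points become groups of sections with compact support. Neither general restriction maps nor an action of Milnor-Witt K-theory is part of the data. They can be reconstructed, so the definition agrees with the established one.

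\begin{Intro}[Theorems \ref{ThmClassical} and \ref{ThmField}]\label{IntroCl}
Let $S$ be a finite-dimensional excellent noetherian scheme with a dimension function $\delta$. Then $\MW_{S,\delta}$, and hence $\SH(S)^\heartsuit$, is equivalent to the category of homological Milnor-Witt cycle modules of \cite{DFJ22}. In particular, Morel's homotopy modules over any field, perfect or not, are equivalent to Milnor-Witt cycle modules.
\end{Intro}

The first assertion uses the construction of the Rost transform in \cite{DFJ22}. Theorem \ref{IntroMain} does not depend on that paper, nor on the case of a perfect field. Finally, the hypothesis on $\delta$ cannot be weakened.

\begin{Intro}[Theorem \ref{ThmOpt}]
Let $S$ be noetherian and let $\delta:S\to\ZZ$ be any function. The pointwise conditions of Theorem \ref{IntroMain} define a t-structure if and only if $\delta$ is a perversity.
\end{Intro}

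There are two difficulties. The first is a connectivity theorem, which earlier work obtained from resolution of singularities. We prove it by counting dimensions in the singular construction. The idea of letting connectivity depend on dimension comes from work of Ayoub \cite{Ayo21} and Druzhinin \cite{Dru19} on Morel's connectivity theorem.

The second difficulty is that cycle complexes have no strict pullbacks along closed immersions. We avoid these pullbacks altogether. We describe $\SH(S)$ using only proper pushforwards, restrictions to open subschemes and pullback to the affine line, for which cycle complexes are strictly functorial. This step builds on the universal property of Drew and Gallauer \cite{DG22}, on Kuijper's treatment of compact supports \cite{Kui22}, and on the criterion for Poincar\'e duality of Zavyalov \cite{Zav23} and Scholze \cite{Sch}. Lemma \ref{LemEuler} is an analogue of the $\PP^1$-homotopy invariance of Annala, Hoyois and Iwasa \cite{AHI25}. Related reductions to the affine line occur in the work of Scholze and Aoki on ring stacks (see \cite{Aok26}).

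\subsection{Outline of the paper}

Section \ref{SecBM} describes motivic spectra as Borel-Moore theories. Section \ref{SecCycle} introduces perversities and cycle modules, proves the connectivity theorem, and attaches a cycle module to each object of the heart. Section \ref{SecEquiv} constructs the inverse functor. Section \ref{SecApp} contains the comparison with the classical axioms, the case of a field, and the optimality statement.

\subsection{Notation}

The base $S$ is quasi-compact and quasi-separated. Unless we say otherwise, $S$-schemes are separated and finitely presented, closed subschemes are finitely presented, and open subschemes are quasi-compact. We write $\pi$ for any projection $\AAA^1_X\to X$, and $\underline n=\{1,\dots,n\}$.

Indexing is homological. A spectrum is $m$-connective (resp.\ $m$-truncated) if its homotopy groups vanish in degrees $<m$ (resp.\ $>m$). Mapping spectra are denoted by $\map$. We write $\Ch$ for the ordinary category of chain complexes of abelian groups, and $|C|$ for the spectrum associated with a complex $C$. A \emph{tensor category} is a stable presentably symmetric monoidal $\infty$-category. A \emph{tensor functor} is a symmetric monoidal functor preserving colimits.

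\section{Borel-Moore theories}\label{SecBM}

\subsection{Recollection and notations}

\begin{Par}{\sc Systems of categories.}
Let $\mathcal S$ be the category of schemes of finite type over $\ZZ$, and let $D$ be a functor from $\mathcal S^{op}$ to tensor categories. Consider the following conditions.
\begin{description}
\item[(Pr)] For $p$ proper, the right adjoint $p_*$ of $p^*$ preserves colimits and satisfies base change and the projection formula.
\item[(Op)] For $j$ an open immersion, $j^*$ has a left adjoint $j_!$ satisfying base change and the projection formula.
\item[(Gl)] $D(\varnothing)=0$, and $j_!j^*\to\mathrm{id}\to i_*i^*$ is a cofibre sequence for every closed immersion $i$ with open complement $j$.
\end{description}
Under these conditions $i_*$ and $j_!$ are fully faithful. The functors $j_!$ commute with proper pushforwards, as one checks after applying $i^*$ and $j^*$. Deligne's construction therefore gives functors $f_!$ for separated $f$, with base change and projection formula (see \cite[\S2.2]{CD19} or \cite[Lecture IV]{Sch}). For $f:X\to S$, put $[X]=f_!\un$. Then $[X\times_SY]=[X]\otimes[Y]$, and there are cofibre sequences $[X-Z]\to[X]\to[Z]$.

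We call $D$ a \emph{Borel-Moore system} if it satisfies (Pr), (Op), (Gl), and $\LL=[\AAA^1]$ is invertible. We then put $\TT=\LL^{-1}$. A morphism of such systems is a natural transformation commuting with the functors $p_*$. By (Gl) it commutes with $j_!$, hence with $f_!$.

We call $D$ a \emph{coefficient system} if it satisfies (Gl) and the following three conditions. For $f$ smooth, $f^*$ has a left adjoint $f_\sharp$ satisfying base change and the projection formula. The functors $\pi^*$ are fully faithful. The object $\pi_\sharp i_*\un$ is invertible, where $i$ is the zero section. Morphisms of coefficient systems are required to commute with $f_\sharp$.
\end{Par}

\begin{Par}\label{Facts}
Let $\Prop_S$ be the category of proper $S$-schemes. We use three known results.
\begin{enumerate}
\item $\SH$ is the initial coefficient system \cite[Theorem 7.14]{DG22}.
\item Coefficient systems are Borel-Moore systems, and their morphisms commute with proper pushforwards (\cite{Ayo07}, \cite[2.4.50, 2.4.53]{CD19}).
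\item If $D$ satisfies (Pr), there is an essentially unique family of symmetric monoidal functors $\Prop_S^{op}\to D(S)$, natural in $S$ and commuting with proper pushforwards. It sends $p:X\to S$ to $p_*\un$. This is the description of the initial pullback formalism in \cite[\S3]{DG22}, applied to proper morphisms and to the categories $D(S)^{op}$.
\end{enumerate}
In $\SH(S)$, we identify $\TT$ with $\AAA^1/(\AAA^1-0)=\Gm[1]$ by the purity isomorphism.
\end{Par}

\begin{Def}\label{DefBM}
Let $\CC_S$ be the category of $S$-schemes in which a morphism from $X$ to $Y$ is an open subscheme $U\subset X$ together with a proper $S$-morphism $U\to Y$.

Let $\BB_S$ be the category of pairs $(X,I)$, with $X$ an $S$-scheme and $I$ a finite set. A morphism $(X,I)\to(Y,J)$ is an injection $\alpha:I\to J$ together with a morphism $X\times\AAA^{J-\alpha(I)}\to Y$ of $\CC_S$.

A \emph{Borel-Moore theory} is a functor $E:\BB_S\to\Sp$ with the following properties.
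\begin{description}
\item[(B1)] $E(\varnothing,I)=0$, and $E(Z,I)\to E(X,I)\to E(X-Z,I)$ is a cofibre sequence for every closed $Z\subset X$. The nullhomotopy comes from the factorization through $\varnothing$.
\item[(B2)] The canonical map $E(X,I)\to E(\AAA^1_X,I\sqcup\{*\})$ is an equivalence.
\end{description}
We write $\BM(S)$ for the $\infty$-category of Borel-Moore theories.
\end{Def}

The category $\BB_S$ is symmetric monoidal under $(X\times_SY,I\sqcup J)$. The diagrams in (B1) and (B2) are stable under this product. Hence $\BM(S)$ is a tensor category, obtained as a localization of $\Fun(\BB_S,\Sp)$ with its Day convolution. It is generated by the images $y(X,I)$ of the corepresentable functors. These are compact, because colimits of Borel-Moore theories are computed objectwise.

\begin{Lem}\label{LemSystem}
The functor $S\mapsto\BM(S)$ is a Borel-Moore system, and $[X]=y(X,\varnothing)$.
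\end{Lem}
\begin{proof}
For $f:S'\to S$ separated, we have a base change functor $\BB_S\to\BB_{S'}$ and a forgetful functor $\BB_{S'}\to\BB_S$. The forgetful functor is left adjoint to base change if $f$ is proper, and right adjoint to it if $f$ is an open immersion. Both functors preserve the diagrams in (B1) and (B2). Since $y$ is contravariant, they induce adjunctions $f^*\dashv f_*$ and $f_!\dashv f^*$ respectively, between colimit-preserving functors. Base change and the projection formula hold on generators by transitivity of fibre products. On generators, (Gl) is (B1). Finally, $y(S,\{*\})$ is inverse to $[\AAA^1]$ by (B2).
\end{proof}

\subsection{Duality theorem}

In this subsection $D$ is a Borel-Moore system. We show that it is a coefficient system. The first two lemmas take place over $\Spec\ZZ$.

\begin{Lem}\label{LemEuler}
The restriction to the origin $e_0:\LL\to\un$ is zero.
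\end{Lem}
\begin{proof}
The automorphism group of the invertible object $\LL\otimes\LL=[\AAA^2]$ is abelian. The translation $(x,y)\mapsto(x+1,y)$ is the commutator of $(x,y)\mapsto(x+y,y)$ and $(x,y)\mapsto(x,y+1)$. So it acts trivially on $\LL\otimes\LL$, and $x\mapsto x+1$ acts trivially on $\LL$. Thus $e_0$ equals the restriction $e_1$ to the point $1$.

Let $r_a:[\PP^1]\to\un$ be the restriction to a point $a$. The maps $r_0$ and $r_1$ agree on both summands of $[\PP^1]=\LL\oplus\un$. Applying the automorphism $x\mapsto x/(1-x)$ gives $r_0=r_\infty$. But $r_\infty$ vanishes on $\LL$.
\end{proof}

\begin{Lem}\label{LemClass}
Let $i$ be the origin of $\AAA^1$. There is a map $\gamma:i_*\un\to\pi^*\TT$ such that $\pi_!\gamma$ is invertible.
\end{Lem}
\begin{proof}
View $\AAA^2$ as a scheme over $\AAA^1$ through $(u,v)\mapsto uv$. This is the deformation to the normal cone of the origin. The locus $v=0$ is an affine line lying over the origin, and its complement is $\AAA^1\times\Gm$. We obtain a boundary map $b:i_*\LL\to\pi^*[\Gm][1]$.

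The map $\pi_!b:\LL\to\LL\otimes[\Gm][1]$ is the boundary map following the restriction $[\AAA^2]\to[\{v=0\}]$. That restriction is $\LL\otimes e_0=0$, so $\pi_!b$ has a retraction. As $\LL$ is invertible, the retraction is $\LL\otimes\rho$ for some $\rho:[\Gm][1]\to\un$. Take $\gamma=\TT\otimes(\pi^*\rho\circ b)$.
\end{proof}

The next criterion is from \cite[\S3]{Zav23} and \cite[Lecture V]{Sch}. We omit pullbacks of $\omega$ from the notation.

\begin{Lem}\label{LemCrit}
Let $f:Y\to X$ be separated, with diagonal $\Delta$ and projections $p_1,p_2:Y\times_XY\to Y$. Let $\omega\in D(X)$ be invertible, and let $\tr:f_!\omega\to\un$ and $c:\Delta_!\un\to\omega$ be maps. Assume that for $a=1,2$ the composite
\[
\theta_a:\ \un_Y=p_{a!}\Delta_!\un\xrightarrow{\ c\ }p_{a!}\omega\simeq f^*f_!\omega\xrightarrow{\ \tr\ }\un_Y
\]
is invertible. Then $f_\sharp=f_!(\omega\otimes-)$ is left adjoint to $f^*$, with counit induced by $\tr$. It satisfies base change and the projection formula, and commutes with every morphism of Borel-Moore systems $D\to D'$.
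\end{Lem}
\begin{proof}
The map $c$ gives $A=p_{1!}(\Delta_!\un\otimes p_2^*A)\to p_{1!}(\omega\otimes p_2^*A)=f^*f_\sharp A$. The map $\tr$ gives $f_\sharp f^*B=f_!\omega\otimes B\to B$. The two triangle composites are induced by $\theta_1$ and $\theta_2$, the second one up to the symmetry of $\omega\otimes\omega$, which is multiplication by a unit. So they are invertible. Hence both composites of the induced maps between $\Hom(A,f^*B)$ and $\Hom(f_\sharp A,B)$ are bijective, and we have an adjunction.

The data $(\omega,\tr,c)$ and the hypothesis are preserved by base change and by $D\to D'$. The exchange isomorphisms for $f_!$ are compatible with the resulting counits, so they are the exchange transformations for $f_\sharp$. The same applies to the projection formula.
\end{proof}

\begin{The}\label{ThmDuality}
Every Borel-Moore system is a coefficient system, and every morphism of Borel-Moore systems is a morphism of coefficient systems.
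\end{The}
\begin{proof}
Call $f$ \emph{good} if, in all Borel-Moore systems and after any base change, $f_\sharp$ exists and has the properties in the last sentence of Lemma \ref{LemCrit}. Open immersions are good, and so are composites of good morphisms.

\emph{The affine line.} Take $\omega=\TT$ and $\tr_\pi=(\pi_!\gamma)^{-1}$. Let $c$ be the pullback of $\gamma$ along $x_1-x_2:\AAA^2\to\AAA^1$. In the coordinates $(x_a,x_1-x_2)$, the map $p_{a!}c$ is a base change of $\pi_!\gamma$. So $\theta_a$ is invertible and $\pi$ is good. The counit is invertible, so $\pi^*$ is fully faithful. Moreover $\pi_\sharp i_*\un=\TT$ is invertible.

\emph{Standard \'etale morphisms.} Let $X$ be affine, let $W\subset\AAA^1_X$ be open, and let $g\in\OO(X)[x]$. Assume that $g'$ is invertible on $Y=W\cap g^{-1}(0)$, and write $f:Y\to X$ and $k:Y\to W$. Pulling back $\gamma$ along $g$ gives $k_*\un\to\TT$ on $W$. Pushing forward to $X$ gives
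\[
\tr_f:\ f_!\un\longrightarrow[W]\otimes\TT\longrightarrow[\AAA^1_X]\otimes\TT\xrightarrow{\ \tr_\pi\ }\un .
\]
Take $\omega=\un$, and let $c$ be the counit of the open immersion $\Delta$. The construction of $\tr_f$ commutes with base change. So it suffices to prove the following: for any section of $f$, the restriction $\lambda\in\End(\un_X)$ of $\tr_f$ to that section is invertible.

A translation of $\AAA^1_X$ changes $\tr_\pi$ by a unit, so we may assume that the section is $x=0$. Then $g=xq(x)$, with $q(0)$ invertible. The element $\lambda$ does not change if we shrink $W$ around the zero section. It is therefore an invariant $\lambda(q)$, defined for every polynomial $q$ with invertible constant term, and compatible with base change. Apply this to $q(sx)$ over $\AAA^1_X$, with coordinate $s$. Since $\pi^*$ is fully faithful, the values at $s=0$ and $s=1$ agree. Thus $\lambda(q)=\lambda(q(0))$. The latter is invertible, because $x\mapsto q(0)x$ is an automorphism of $\AAA^1_X$ and $\pi_!\gamma$ is invertible. So $f$ is good.

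\emph{Smooth morphisms.} A smooth morphism $f:Y\to X$ is, locally on $Y$, a composite of morphisms of the preceding kinds and of open immersions. Choose a finite open cover on whose members $f$ is good. By Mayer-Vietoris, which follows from (Gl), every object of $D(Y)$ is a finite colimit of objects $j_!A$, where $j$ is the inclusion of an intersection of members of the cover. On $j_!A$, the left adjoint of $f^*$ is defined and equals $(fj)_\sharp A$, and the exchange transformations are invertible. Hence $f$ is good.
\end{proof}

\subsection{Application to motivic spectra}

An \emph{abstract blow-up square} is the cartesian square formed by a closed immersion $Z\to P$ and a proper morphism $P'\to P$ which is an isomorphism over $P-Z$. A functor from $\Prop_S$ or $\Prop_S^{op}$ to a stable $\infty$-category is \emph{excisive} if it kills $\varnothing$ and sends these squares to cartesian squares. A functor on $\CC_S$ or $\CC_S^{op}$ is \emph{localizing} if it satisfies the analogue of (B1). Localizing functors restrict to excisive ones. For varieties, Step 1 below is due to Kuijper \cite{Kui22}.

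\begin{Lem}\label{LemUniv}
Let $S\in\mathcal S$, and let $\mathcal V$ be a tensor category. Restriction identifies tensor functors $\BM(S)\to\mathcal V$ with the excisive symmetric monoidal functors $h:\Prop_S^{op}\to\mathcal V$ for which the fibre of $h(\PP^1)\to h(\infty)$ is invertible.
\end{Lem}
\begin{proof}
\emph{Step 1: localizing functors are equivalent to excisive functors.} Let $\mathcal A$ be the category of excisive presheaves of spectra on $\Prop_S$. These are the sheaves for the topology generated by abstract blow-up squares, by Voevodsky's theorem \cite[Theorem 3.2.5]{AHW17}. Let $\mathcal A'$ be the category of localizing presheaves on $\CC_S$.

For an $S$-scheme $X$, let $h_X$ be the presheaf of pointed sets $P\mapsto\Hom_{\CC_S}(P,X)$ on $\Prop_S$. Choose a Nagata compactification $\bar X$ with boundary $B$. We claim that the map of presheaves $\bar X/B\to h_X$ is a local isomorphism.

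Let $(U\subset P,\ g:U\to X)$ be a section of $h_X$, and let $P'\subset P\times_S\bar X$ be the closure of the graph of $g$. Then $P'\to P$ is an isomorphism over $U$. Since $g$ is proper, the preimage of $X$ in $P'$ is $U$. So the section lifts on the cover $\{P',(P-U)_{red}\}$. Next, suppose that two maps $P\to\bar X$ give the same section $(U,g)$. They agree on the schematic closure of $U$, and they both map $(P-U)_{red}$ to $B$. This proves the claim.

Let $Z\subset X$ be closed, and choose a closed subscheme $Z'\supset B$ of $\bar X$ with $Z'\cap X=Z$. Then $h_Z\to h_X\to h_{X-Z}$ is locally the cofibre sequence $Z'/B\to\bar X/B\to\bar X/Z'$. Hence restriction followed by sheafification, defined on presheaves which kill $\varnothing$, factors through the localization $\mathcal A'$. It follows that the restriction $\mathcal A'\to\mathcal A$ preserves colimits, and sends the generator attached to $X$ to $\Sigma^\infty(\bar X/B)$. Taking $X$ proper, we see that its left adjoint is fully faithful. The image of this left adjoint generates $\mathcal A'$, so it is an equivalence.

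The compact objects of $\mathcal A$ and $\mathcal A'$ are the universal idempotent complete stable targets of excisive and localizing functors. So the conclusion holds for functors of either variance. In particular, the tensor functor from excisive functors $\Prop_S\to\Sp$ to localizing functors $\CC_S\to\Sp$ is an equivalence.

\emph{Step 2: inverting the affine line.} This is the usual theory of symmetric spectra. Let $\mathbb F$ be the groupoid of finite sets, and let $\iota:\CC_S\times\mathbb F\to\BB_S$ be the inclusion. In this step, $y$ denotes corepresentable functors before localization. The restriction $\iota^*$ is conservative and preserves colimits. The definition of the morphisms of $\BB_S$ gives
\[
\iota^*y(X,I)=y(X,I)\otimes A,\qquad A(Y,J)=\Sigma^\infty_+\Hom_{\CC_S}(\AAA^J_S,Y).
\]
The algebra $A=\iota^*\un$ is the free commutative algebra on $y(\AAA^1_S,\{*\})$. By the Barr-Beck theorem \cite[Proposition 5.29]{MNN17}, $\Fun(\BB_S,\Sp)$ is the category of $A$-modules.

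A tensor functor from it to $\mathcal V$ thus consists of a symmetric monoidal functor $h:\CC_S^{op}\to\mathcal V$, an object $\tau$, and a map $h(\AAA^1)\otimes\tau\to\un$. It factors through $\BM(S)$ exactly when $h$ is localizing and this map is invertible. The space of choices of $\tau$ and of such an invertible map is contractible if $h(\AAA^1)$ is invertible, and empty otherwise. Now apply Step 1.
\end{proof}

\begin{The}\label{ThmBM}
For every $S$ there is an equivalence $\SH(S)\simeq\BM(S)$. It sends $\EE$ to the theory $(X,I)\mapsto\map([X]\otimes\TT^{\otimes I},\EE)$.
\end{The}
\begin{proof}
First let $S$ range over $\mathcal S$. By \ref{Facts}(3) and Lemma \ref{LemUniv}, the functors $X\mapsto p_*\un$ extend to a natural transformation $\Psi:\BM\to\SH$. Naturality passes to the extension because Lemma \ref{LemUniv} describes an inclusion of connected components. The transformation $\Psi$ commutes with proper pushforwards. Indeed, it suffices to check this on the generators $[X]\otimes\TT^n$ with $X$ proper, where it holds by construction.

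By Lemma \ref{LemSystem} and Theorem \ref{ThmDuality}, $\Psi$ is a morphism of coefficient systems. By \ref{Facts}(1), there is a morphism $\Phi:\SH\to\BM$, and $\Psi\Phi\simeq\mathrm{id}$. By \ref{Facts}(2), $\Phi\Psi$ commutes with proper pushforwards. By \ref{Facts}(3) and Lemma \ref{LemUniv}, it is the identity. The formula follows from $\Psi y(X,I)=[X]\otimes\TT^{\otimes I}$.

A general $S$ is a cofiltered limit of schemes $S_\alpha\in\mathcal S$ with affine transition maps \cite[C.9]{TT90}. The objects and morphisms of $\BB_S$, and the diagrams in (B1) and (B2), descend to some $S_\alpha$. So $\BM(S)$ is the colimit of the tensor categories $\BM(S_\alpha)$. The same is true of $\SH(S)$ \cite[Appendix C]{Hoy14}.
\end{proof}

\begin{Par}\label{DefEq}
We now identify the two categories. For $q\in\ZZ$, put
\[
\EE_q(X)=\map([X]\otimes\LL^{q},\EE).
\]
For $n\geq0$ we have $\EE_{-n}(X)=\EE(X,\underline n)$ and $\EE_n(X)=\EE(\AAA^n_X,\varnothing)$. The $\EE_q$ are localizing functors on $\CC_S$, and they come with equivalences $\pi^*:\EE_q(X)\to\EE_{q-1}(\AAA^1_X)$. On homotopy groups, these structures are the usual pushforwards, boundary maps and Gysin maps of Borel-Moore homology.
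\end{Par}

\section{From motivic spectra to Milnor-Witt cycle modules}\label{SecCycle}

\subsection{Perversities}

Let $\delta:S\to\ZZ$ be a function. If $x$ is a point of an $S$-scheme lying over $s$, put
\[
\delta(x)=\delta(s)+\trdeg(\kappa(x)/\kappa(s)).
\]
For a subset $Y$, put $\delta(Y)=\sup_{y\in Y}\delta(y)$, and let $Y_{(p)}$ be the set of its points with $\delta=p$.

\begin{Def}\label{DefPerv}
The function $\delta$ is a \emph{perversity} if the following conditions hold.
\begin{description}
\item[(P1)] On every $S$-scheme, $\delta$ decreases strictly along non-trivial specializations.
\item[(P2)] Every point $x$ of an $S$-scheme lies in a closed subscheme $Z$ with $\delta(Z)=\delta(x)$.
\item[(P3)] Either $\delta$ is bounded below, or the space of $S$ is noetherian.
\end{description}
\end{Def}

By (P2) and compactness of the constructible topology, we have:
\begin{equation}\label{Hull}
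\text{every constructible $Y\subset X$ lies in a closed subscheme $Z$ with $\delta(Z)=\delta(Y)<\infty$.}
\end{equation}
A perversity on $S$ induces one on every $S$-scheme. If the space of $S$ is noetherian, then so is the space of every $S$-scheme \cite{OP68}, and (P2) follows from (P1).

\begin{Exe}\label{ExPerv}
(1) Let $S$ be noetherian, and let $\delta$ decrease strictly along specializations in $S$. For example, take $\delta(s)=-\dim\OO_{S,s}$. If $x$ specializes to $x'$, with images $s$ and $s'$, the dimension inequality gives
\[
\dim\OO_{\bar x,x'}+\trdeg(\kappa(x')/\kappa(s'))\leq\dim\OO_{\bar s,s'}+\trdeg(\kappa(x)/\kappa(s)).
\]
Since $\dim\OO_{\bar s,s'}\leq\delta(s)-\delta(s')$, the function $\delta$ is a perversity.

(2) On a valuation ring of finite rank, $\delta(s)=\dim\bar s$ is a perversity. The inequality above follows from Abhyankar's inequality, applied to valuations dominating $\OO_{\bar x,x'}$.

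(3) Let $S$ be integral over a noetherian scheme $S_0$ with a bounded perversity. The pullback of $\delta$ is a perversity. Indeed, every $S$-scheme is integral over a scheme of finite type over $S_0$, compatibly with $\delta$. This gives (P1) by incomparability, and (P2) by taking preimages.
\end{Exe}

From now on, $\delta$ is a perversity. Let $G$ be a Zariski sheaf of spectra on an $S$-scheme $X$. We extend it by colimits to \emph{pro-open} subsets, that is, to intersections of quasi-compact open subsets. For $Z$ closed, $G_Z(W)$ denotes the fibre of $G(W)\to G(W-Z)$. For $x\in X$, choose $Z$ as in (P2). Then $Z$ meets $X_x=\Spec\OO_{X,x}$ only in $x$, and we put $G^!_x=G_Z(X_x)$. This does not depend on $Z$. The \emph{niveau filtration} is $F_pG=\colim_{\delta(Z)\leq p}G_Z$.

\begin{Lem}\label{LemDev}
Let $W\subset X$ be pro-open.
\begin{enumerate}
\item The group $\pi_n\gr_pG(W)$ is the group of sections with compact support of a sheaf on a locally profinite space with underlying set $W_{(p)}$. The stalks of this sheaf are the groups $\pi_nG^!_x$.
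\item If $G^!_x$ is $m$-connective (resp.\ $m$-truncated) for all $x\in W$, then so is $G(W)$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $\delta(Z)\leq p$. By (P2), $Z_{(p)}$ is the intersection of the sets $Z-Z'$ with $\delta(Z')<p$. By (P1), it has no non-trivial specializations. So $Z_{(p)}\cap W$ is profinite, and it is open and closed in the corresponding set for any larger $Z$. The restriction of $G_Z$ to it sends finite disjoint unions to products. Its homotopy groups are therefore sheaves, with stalks $\pi_nG^!_x$. Since $\gr_pG(W)=\colim_ZG_Z(Z_{(p)}\cap W)$, we get (1).

If $\delta$ is bounded, the filtration is finite and (2) follows from (1). Otherwise $W$ is noetherian, and we prove (2) for $G_Z(W)$ by noetherian induction on the closed subset $Z\subset W$. If $z$ is a generic point of $Z$, there is a cofibre sequence
\[
\colim_{z\notin Z'\subset Z}G_{Z'}(W)\to G_Z(W)\to G^!_z .
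\]
Both properties are stable under extensions and filtered colimits.
\end{proof}

By (B1), $G=\EE_q$ is a Zariski sheaf on $X$, and $G_Z(U)=\EE_q(Z\cap U)$. We write $\EE_q(x)$ for $G^!_x$.

\subsection{Milnor-Witt cycle modules}

We first give a definition valid for all $S$, and then translate it into the language of fields.

\begin{Def}\label{DefMW}
A \emph{Milnor-Witt cycle module} $M$ over $(S,\delta)$ consists of functors $C(-,M_q):\CC_S\to\Ch$ for $q\in\ZZ$, and natural maps $\pi^*:C(X,M_q)\to C(\AAA^1_X,M_{q-1})$, satisfying the following axioms.
\begin{description}
\item[(M1)] For $Z\subset X$ closed, $0\to C(Z,M_q)\to C(X,M_q)\to C(X-Z,M_q)\to0$ is exact.
\item[(M2)] The group $C_{p+q}(X,M_q)$ is zero if $\delta(X)<p$. Each of its elements is supported on (that is, comes from) a closed subscheme $Z$ with $\delta(Z)\leq p$.
\item[(M3)] The maps $\pi^*$ are quasi-isomorphisms.
\item[(M4)] The cyclic permutation of the coordinates of $\AAA^3$ fixes the image of $(\pi^*)^3$ pointwise.
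\end{description}
Morphisms are natural transformations commuting with $\pi^*$. We obtain a category $\MW_{S,\delta}$.
\end{Def}

\begin{Par}\label{FieldData}
Assume that the space of $S$ is noetherian. An \emph{$S$-field} is a field $K$ finitely generated over a residue field of $S$. It has a dimension $\delta(K)$, defined as for points. Consider the following data.
\begin{description}
\item[(D1)] Abelian groups $M_n(K)$, for all $n\in\ZZ$ and all $S$-fields $K$.
\item[(D2)] Functorial corestrictions $M_n(L)\to M_n(K)$, for finite extensions $L/K$.
\item[(D3)] Maps $\res:M_n(K)\to M_n(K(t))$.
\item[(D4)] Residues $\partial_\OO:M_n(K)\to M_{n-1}(\kappa)$, for every local domain $\OO$ essentially of finite type over $S$ whose fraction field $K$ and residue field $\kappa$ satisfy $\delta(K)=\delta(\kappa)+1$.
\end{description}
For $X$ separated of finite type over $S$, put
\begin{equation}\label{RS}
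C_{p+q}(X,M_q)=\bigoplus_{x\in X_{(p)}}M_{p+q}(\kappa(x)).
\end{equation}
Define $d$, $f_*$ and $\pi^*$ componentwise, as in \cite[\S3]{Ros96}. The components of $d$ are the residues of the rings $\OO_{\bar x,y}$. Those of $f_*$ are the corestrictions along the extensions $\kappa(x)/\kappa(f(x))$ which are finite. Those of $\pi^*$ are the maps $\res$. The rules are:
\begin{description}
\item[(FD)] The map $d$ takes values in the direct sum.
\item[(C)] $d\circ d=0$.
\item[(R)] For $f$ proper, $f_*$ commutes with $d$. The map $\pi^*$ commutes with $d$ and with $f_*$.
\item[(H)] The sequence $0\to M_n(K)\to M_n(K(t))\to\bigoplus_PM_{n-1}(K[t]/P)\to0$ is exact, where $P$ ranges over the monic irreducible polynomials.
\item[(S)] The cyclic permutation of $t_1,t_2,t_3$ fixes the image of $M_n(K)$ in $M_n(K(t_1,t_2,t_3))$ pointwise.
\end{description}
\end{Par}

\begin{Pro}\label{PropFields}
If the space of $S$ is noetherian, formula \eqref{RS} gives an equivalence between the category of data \ref{FieldData} satisfying these five rules and $\MW_{S,\delta}$.
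\end{Pro}
\begin{proof}
Such data satisfy (M1), (M2) and (M4). The cone of $\pi^*$ defines a Zariski sheaf $G$ on $X$, and $G^!_x=0$ for all $x$ by (H). So (M3) follows from Lemma \ref{LemDev}.

Conversely, let $M$ be a cycle module. By (M1), it sends bijective closed immersions to isomorphisms. A separated scheme of finite type over $S$ is a cofiltered limit of finitely presented ones along closed immersions \cite[Theorem 4.3]{Con07}. These immersions are eventually bijective, since the spaces are noetherian. Open subschemes and proper morphisms spread out along such limits. So $M$ extends uniquely to separated schemes of finite type, with the same properties.

Put $M_n(K)=C_n(X,M_{n-\delta(K)})$, where $X$ is integral with function field $K$. By (M1) and (M2), this group does not change when $X$ is replaced by a dense open subscheme, so it is independent of $X$. The same axioms give \eqref{RS}, because a closed subset $Z$ with $\delta(Z)\leq p$ has finitely many points with $\delta=p$, and they are generic points of $Z$.

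Finite morphisms of models give (D2), and $\pi^*$ gives (D3). The component of $d$ at a point $y$ of an integral scheme does not change on shrinking around $y$, and gives (D4). Naturality for closed immersions and for open restrictions shows that $d$, $f_*$ and $\pi^*$ have the stated components. It also shows that morphisms of cycle modules respect \eqref{RS}. Rule (H) is (M3) at a generic point, and the other rules are immediate.
\end{proof}

We return to a general base.

\begin{Lem}\label{LemImage}
The map $(\pi^*)^r:C(X,M_q)\to C(\AAA^r_X,M_{q-r})$ is injective. An element $a$ of degree $p+q$ lies in its image if and only if there are closed subschemes $Z,Z'\subset X$, with $\delta(Z)\leq p$ and $\delta(Z')<p$, such that $a$ is supported on $\AAA^r_Z$ and $da$ on $\AAA^r_{Z'}$.
\end{Lem}
\begin{proof}
By (M1) and (M2), we may assume $\delta(X)\leq p$. Take the colimit of the quasi-isomorphisms $(\pi^*)^r$ over the open subschemes $X-Z'$ with $\delta(Z')<p$. The terms of degree $p+q$ do not change. In the colimit, the source is concentrated in degree $p+q$, and the target vanishes in higher degrees. So the source is identified with the cycles of degree $p+q$ in the target.
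\end{proof}

\begin{Par}\label{Epsilon}
By Lemma \ref{LemImage}, the image of $(\pi^*)^2$ is stable under the exchange of the two coordinates. This defines a natural involution $\epsilon$ of $C(X,M_q)$. The transpositions $(12)$ and $(23)$ act on the image of $(\pi^*)^3$ through $\epsilon$ on $C(X,M_q)$ and on $C(\AAA^1_X,M_{q-1})$ respectively. So (M4) says that $\epsilon$ commutes with $\pi^*$. Consequently, every transposition acts on the image of $(\pi^*)^r$ through $\epsilon$.
\end{Par}

\subsection{The perverse homotopy t-structure}

The \emph{$\delta$-homotopy t-structure} on $\SH(S)$ is generated by the objects
\[
[X]\otimes\LL^q[\delta(X)+q],\qquad X\neq\varnothing,\ q\in\ZZ .
\]
For a dimension function, this is the definition of \cite{BD17}. Call $\EE$ \emph{pointwise connective} if $\EE_q(x)$ is $(\delta(x)+q)$-connective for all $q$ and all points $x$ of $S$-schemes. This property is stable under colimits, extensions, and tensor product with powers of $\Gm=\LL^{-1}[-1]$.

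\begin{Pro}\label{PropConn}
If $Y$ is smooth over $S$, then $\Sigma^\infty_+Y[\delta(S)]$ is pointwise connective.
\end{Pro}
\begin{proof}
For a point $v$ of a smooth $S$-scheme $V$ of relative dimension $r$, put $e(v)=\delta(v)-r$. Then $e\leq\delta(S)$. The function $e$ is invariant under \'etale morphisms, and increases strictly under generization. Call a Nisnevich sheaf of spectra $F$ on smooth $S$-schemes \emph{admissible} if $F^!_v$ is $e(v)$-connective for all $(V,v)$.

\emph{Step 1: $F$ is admissible if and only if each henselian stalk $F(V^h_v)$ is $e(v)$-connective.} By Nisnevich excision there is a cofibre sequence
\[
F^!_v\to F(V^h_v)\to\colim_{(V',v')}F(V'_{v'}-v'),
\]
where $(V',v')$ ranges over the Nisnevich neighbourhoods of $v$. Suppose that $F^!_w$ is $e(w)$-connective whenever $e(w)>e(v)$. Then the last term is $(e(v)+1)$-connective by Lemma \ref{LemDev}, so the two conditions at $v$ are equivalent. We conclude by descending induction on $e$.

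\emph{Step 2: motivic localization preserves admissibility.} Let $F$ be admissible. All points of $V'_{v'}\times\AAA^n$ satisfy $e\geq e(v)-n$. By Lemma \ref{LemDev}, $F(V^h_v\times\AAA^n)$ is therefore $(e(v)-n)$-connective. In the skeletal filtration of the realization of $F(V^h_v\times\Delta^\bullet)$, the $n$-th graded piece is the $n$-fold suspension of a direct summand of $F(V^h_v\times\Delta^n)$. So this realization is $e(v)$-connective.

Sheafification does not change henselian stalks. By Step 1, $L_{Nis}\mathrm{Sing}\,F$ is admissible. The motivic localization $L_{mot}F$ is the colimit of the iterates of this construction, so it is admissible too.

\emph{Step 3: if $F$ is motivic and admissible, so is $\Omega_{\Gm}F$.} Since $\Gm[1]=\AAA^1/(\AAA^1-0)$, we have $(\Omega_{\Gm}F)^!_v=F^!_{(v,0)}[1]$, where $(v,0)\in\AAA^1_V$. Moreover $e(v,0)=e(v)-1$.

\emph{Step 4.} Let $\EE=\Sigma^\infty_+Y[\delta(S)]$. Its underlying sheaf of spectra in weight $m$ is
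\[
F^m=\colim_n\ \Omega^n_{\Gm}L_{mot}\,\Sigma^\infty_{S^1}(Y_+\wedge\Gm^{\wedge(n+m)})[\delta(S)].
\]
Before localization, the presheaves in this formula have $\delta(S)$-connective values. So $F^m$ is admissible by Steps 1 to 3. Every $S$-scheme embeds locally as a closed subscheme $Z$ of an affine space $V$, of some dimension $r$, over an open subscheme of $S$. By purity for smooth morphisms, $F^m_Z(V)=\EE_{m-r}(Z)[-m]$, compatibly with shrinking $V$. Thus $\EE_{m-r}(x)$ is $(\delta(x)-r+m)$-connective for all $x\in Z$ and all $m$.
\end{proof}

\begin{The}\label{ThmT}
A motivic spectrum $\EE$ is non-negative (resp.\ non-positive) for the $\delta$-homotopy t-structure if and only if $\EE_q(x)$ is $(\delta(x)+q)$-connective (resp.\ $(\delta(x)+q)$-truncated) for all $q$ and $x$. If all the $\EE_q(x)$ vanish, then $\EE=0$.
\end{The}
\begin{proof}
The last assertion follows from Lemma \ref{LemDev} and Theorem \ref{ThmBM}. By definition, $\EE\leq0$ if and only if every $\EE_q(X)$ is $(\delta(X)+q)$-truncated. This is equivalent to the pointwise condition, by passing to a colimit in one direction and by Lemma \ref{LemDev} in the other.

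We next show that $[X][\delta(X)]$ is pointwise connective. Choose a finitely presented compactification $p:\bar X\to S$, using \cite{Con07} and noetherian approximation. By \eqref{Hull}, we may replace $\bar X$ by a closed subscheme and assume $\delta(\bar X)=\delta(X)$. This changes $X$ only by nilpotents. Let $j:X\to\bar X$ be the inclusion. By Proposition \ref{PropConn} over the base $\bar X$, the spectrum $\EE'=j_\sharp\un[\delta(X)]$ is pointwise connective.

Let $y$ be a point of an $S$-scheme, and let $Z$ be as in (P2) for $y$. By base change, $(p_*\EE')_q(y)=\EE'_q(W)$, where $W$ is the fibre of $Z\times_S\bar X$ over $y$. This fibre is pro-open, and its points satisfy $\delta\geq\delta(y)$. By Lemma \ref{LemDev}, $p_*\EE'=[X][\delta(X)]$ is pointwise connective.

It follows that all non-negative spectra are pointwise connective. Conversely, let $\EE$ be pointwise connective. Then so is $\tau_{\leq-1}\EE$, the cofibre of $\tau_{\geq0}\EE\to\EE$. Its values at points are also $(\delta(x)+q-1)$-truncated. So they vanish, and $\tau_{\leq-1}\EE=0$.
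\end{proof}

\subsection{Cycle module structure}

\begin{Par}\label{Beilinson}
We use the description of the heart of Beilinson's t-structure (\cite[Appendix]{Bei87}; see \cite{Ari21} for spectra). Consider the increasingly filtered spectra $F$ such that, for all $n$, the spectrum $F_n$ is $n$-truncated and $\gr_nF$ is concentrated in degree $n$. These filtrations are complete. The functor $F\mapsto(\pi_n\gr_nF)_n$, with the boundary maps as differential, is an equivalence from their $\infty$-category to $\Ch$. Its inverse sends $C$ to $|C|$ with the stupid filtration.
\end{Par}

\begin{Par}\label{Niveau}
For $\EE\in\SH(S)$, we shift the niveau filtration and put
\[
F_n\EE(X,I)=\colim_{\delta(Z)-|I|\leq n}\EE(Z,I),\qquad F_n\EE_q(X)=\colim_{\delta(Z)+q\leq n}\EE_q(Z).
\]
These filtrations are coherently functorial on $\BB_S$ and $\CC_S$. Indeed, closed immersions are monomorphisms in $\BB_S$, so the system of the $(Z,I)$ is a subobject of $(X,I)$ in the ordinary category $\mathrm{Ind}(\BB_S)$. A morphism $(X,I)\to(Y,J)$ maps $Z\times\AAA^{J-\alpha(I)}$, where it is defined, onto a closed constructible subset with $\delta\leq\delta(Z)+|J|-|I|$. It therefore factors through a closed subscheme with that support. So we have a functor $\ZZ\times\BB_S\to\mathrm{Ind}(\BB_S)$, which we compose with the extension of $\EE$ by filtered colimits. The same argument applies to $\EE_q$, and shows that $\pi^*$ is filtered.

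Let $\EE$ be in the heart. By Theorem \ref{ThmT} and Lemma \ref{LemDev}, these filtrations satisfy the conditions of \ref{Beilinson}. We obtain a functor $N\EE:\BB_S\to\Ch$ and an equivalence
\begin{equation}\label{Real}
|N\EE|\simeq\EE,
\end{equation}
natural in $\EE$. Likewise we obtain complexes $C(X,\hat\EE_q)$ with realization $\EE_q(X)$, and maps $\pi^*$ between them. Explicitly, for $n=p+q$,
\begin{equation}\label{Terms}
C_n(X,\hat\EE_q)=\colim_{\delta(Z)\leq p}\ \colim_{\delta(Z')<p}\ \pi_n\EE_q(Z-Z').
\end{equation}
\end{Par}

\begin{Pro}\label{PropRost}
The assignment $\EE\mapsto\hat\EE$ is a functor $\SH(S)^\heartsuit\to\MW_{S,\delta}$. The involution $\epsilon$ of $\hat\EE$ is multiplication by the element $\varepsilon\in\End(\un_S)$ which represents the symmetry of $\LL\otimes\LL$.
\end{Pro}
\begin{proof}
By (B1) and \eqref{Hull}, the sequence $F_n\EE_q(Z)\to F_n\EE_q(X)\to F_n\EE_q(X-Z)$ is a cofibre sequence. Passing to graded pieces gives (M1). Formula \eqref{Terms} gives (M2), and (B2) gives (M3). A transposition of coordinates acts on $[\AAA^r]=\LL^r$ as $\varepsilon$, and $\varepsilon^2=1$. By \eqref{Terms}, this gives (M4) and the last assertion.
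\end{proof}

When the space of $S$ is noetherian, the groups of \ref{FieldData} are $\hat\EE_n(K)=\pi_n\EE_{n-\delta(K)}(x)$, for any point $x$ with residue field $K$.

\section{An equivalence of categories}\label{SecEquiv}

\setcounter{Def}{0}
\begin{The}\label{ThmMain}
For every perversity $\delta$ on $S$, the functor $\EE\mapsto\hat\EE$ is an equivalence
\[
\SH(S)^\heartsuit\simeq\MW_{S,\delta}.
\]
\end{The}

\subsection{Associated motivic spectrum}

Let $M$ be a cycle module. We define a functor $UM:\BB_S\to\Ch$ on the equivalent full subcategory of pairs $(X,\underline n)$. On objects, put $UM(X,\underline n)=C(X,M_{-n})$.

Given a morphism $(\alpha,\phi):(X,\underline m)\to(Y,\underline n)$, choose a permutation $\sigma$ of $\underline n$ extending $\alpha$. It orders the complement of $\alpha(\underline m)$, so $\phi$ becomes a morphism $\phi_\sigma:\AAA^{n-m}_X\to Y$ of $\CC_S$. Let $\ell(\sigma)\in\ZZ/2$ be the parity of $\sigma$, and put
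\[
UM(\alpha,\phi)=\epsilon^{\ell(\sigma)}\circ(\phi_\sigma)_*\circ(\pi^*)^{n-m}.
\]
By \ref{Epsilon}, this does not depend on $\sigma$. It respects composition, because $\pi^*$ is natural and $\epsilon$ commutes with all the maps involved.

\begin{Lem}\label{LemU}
The functor $U:\MW_{S,\delta}\to\Fun(\BB_S,\Ch)$ is fully faithful.
\end{Lem}
\begin{proof}
A morphism $UM\to UM'$ gives natural maps $\beta_q:C(-,M_q)\to C(-,M'_q)$ for $q\leq0$, commuting with $\pi^*$. Let $q>0$. By Lemma \ref{LemImage}, $(\pi^*)^q$ identifies $C(X,M_q)$ with a subcomplex of $C(\AAA^q_X,M_0)$ which is defined by conditions on supports. The map $\beta_0$ preserves these conditions. So the family extends uniquely to a morphism $M\to M'$.
\end{proof}

\begin{Pro}\label{PropH}
The functor $HM=|UM|$ is a Borel-Moore theory, and the corresponding motivic spectrum lies in the heart.
\end{Pro}
\begin{proof}
Axioms (M1) and (M3) give (B1) and (B2). We have natural equivalences $(HM)_q(X)\simeq|C(X,M_q)|$, by definition for $q\leq0$ and by (M3) for $q>0$.

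Let $x$ be a point, and let $Z$ be as in (P2). Then $(HM)_q(x)$ is the realization of the colimit of the complexes $C(V,M_q)$, over the open neighbourhoods $V$ of $x$ in $Z$. By (M2), these complexes vanish in degrees above $\delta(x)+q$. Every element of lower degree is supported away from $x$, so it dies in the colimit. Now apply Theorem \ref{ThmT}.
\end{proof}

\subsection{First isomorphism}

\begin{Lem}\label{LemNU}
For $\EE$ in the heart, there is a natural isomorphism $N\EE\cong U\hat\EE$.
\end{Lem}
\begin{proof}
By construction, the two functors agree on the objects $(X,\underline n)$, on the morphisms of $\CC_S$, and on the standard maps $(X,\underline n)\to(\AAA^1_X,\underline{n+1})$. Together with the permutations of the sets $\underline n$, these generate all morphisms. A transposition acts on $\TT^{\otimes n}$ as $\varepsilon^{-1}=\varepsilon$. By \eqref{Terms} and Proposition \ref{PropRost}, it acts on $N\EE(X,\underline n)$ as $\epsilon$, just as it does on $U\hat\EE(X,\underline n)$.
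\end{proof}

Let $M$ be a cycle module. By (M1) and (M2), the union of the subcomplexes $C(Z,M_q)$ with $\delta(Z)+q\leq n$ is the part of $C(X,M_q)$ in degrees $\leq n$. So the niveau filtration of $HM$ is the stupid filtration of $UM$, as a functor on $\BB_S$. By \ref{Beilinson} and Lemma \ref{LemNU},
\[
U\widehat{HM}\cong NHM\cong UM .
\]
Lemma \ref{LemU} gives an isomorphism $\widehat{HM}\cong M$, natural in $M$.

\subsection{Second isomorphism}

Let $\EE$ be in the heart. Lemma \ref{LemNU} and \eqref{Real} give natural equivalences of Borel-Moore theories
\[
H\hat\EE=|U\hat\EE|\simeq|N\EE|\simeq\EE .
\]
By Theorem \ref{ThmBM}, these are equivalences of motivic spectra. So $H$ is inverse to $\EE\mapsto\hat\EE$, and Theorem \ref{ThmMain} is proved. \qed

\section{Applications}\label{SecApp}

\subsection{The classical axioms}

Let $S$ be a finite-dimensional excellent noetherian scheme with a dimension function $\delta$. Let $\mathfrak M^{cl}_S$ be the category of homological Milnor-Witt cycle modules of \cite[\S1]{DFJ22}. Such a module has the data (D1), (D2) and (D4). It also has an action of $\mathbf K^{MW}_*(K)$ on $M_*(K)$, and restrictions $M_n(K)\to M_n(L,\omega_{L/K})$ for all extensions $L/K$, where $\omega_{L/K}$ is the determinant of the cotangent complex. We use two results of \cite{DFJ22}.
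\begin{enumerate}
\item[(a)] The complexes \eqref{RS} of such a module are functorial for proper pushforwards and smooth pullbacks, with base change, and (H) holds.
\item[(b)] For $\EE\in\SH(S)$, the groups $\pi_n\EE_{n-\delta(K)}(\Spec K)$ form an object of $\mathfrak M^{cl}_S$, the \emph{Rost transform} of $\EE$. Its corestrictions, restrictions and residues are the pushforwards, Gysin maps and boundary maps of Borel-Moore homology.
\end{enumerate}
Trivializing $\omega_{K(t)/K}$ by $dt$ gives (D3). Rule (S) holds because the cyclic permutation fixes $dt_1\wedge dt_2\wedge dt_3$. By (a), we obtain a forgetful functor $V:\mathfrak M^{cl}_S\to\MW_{S,\delta}$.

Conventions on the order of the twists can multiply $\partial$ and $\res$ by units $\pm\ev{\pm1}$ depending only on $n$ and $\delta(K)$. We normalize them so that $\pi^*$ commutes with $d$. Two such normalizations give isomorphic modules, by rescaling the groups $M_n(K)$.

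\begin{The}\label{ThmClassical}
The functor $V$ is an equivalence. Hence the Rost transform is an equivalence $\SH(S)^\heartsuit\simeq\mathfrak M^{cl}_S$. For every commutative ring $\Lambda$, it identifies the heart of $D_{\AAA^1}(S,\Lambda)$ with the $\Lambda$-linear homological Milnor-Witt cycle modules.
\end{The}
\begin{proof}
By (b) and Theorem \ref{ThmMain}, $V$ is essentially surjective. It is clearly faithful. Let $\beta:VM\to VM'$ be a morphism. We show that it commutes with the forgotten data. We write $\doteq$ for equality up to a factor $\pm\ev{\pm1}$ fixed by the conventions. For $m\in M_n(K)$, the residue rules give $\partial_0([t]\res m)\doteq m$, and $[t]\res m$ has no other residue on $\AAA^1_K$.

\emph{The forms $\ev a$.} For $a\in K^\times$, let $\sigma_a$ be the action on $M_*(K(t))$ of the automorphism $t\mapsto at$. It is part of (D2), so it commutes with $\beta$. Since $dt$ is multiplied by $a$, we have $\sigma_a\res m=\res(\ev am)$. As $\res$ is injective, $\beta$ commutes with $\ev a$, for every $K$ and $a$.

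\emph{The Hopf element.} From $\ev t=1+\eta[t]$ we get $\partial_0(\ev t\res m)\doteq\eta m$. So $\beta$ commutes with $\eta$.

\emph{The symbols $[a]$.} The elements $\beta([t]\res m)$ and $[t]\res\beta m$ have the same residues on $\AAA^1_K$. By (H),
\begin{equation}\label{Diff}
\beta([t]\res m)-[t]\res\beta m=\res c
\end{equation}
for some $c\in M'_{n+1}(K)$. Since $[-t][t]=0$, both terms on the left are fixed by $\ev{-t}$. Hence $\eta[-t]\res c=0$, and taking the residue at $0$ gives $\eta c=0$. So $\sigma_a$ fixes $\res c$. On the other hand, $[at]=[a]+\ev a[t]$ gives
\[
(\sigma_a-1)([t]\res m)=\res(\ev a[a]m).
\]
Applying $\sigma_a-1$ to \eqref{Diff}, we find that $\beta$ commutes with $\ev a[a]$, hence with $[a]$.

\emph{Restrictions.} Let $L=K[t]/(P)$, and trivialize $\omega_{L/K}$ by means of $P$ and $dt$. By rule (R3d$'$) of \cite{DFJ22}, the restriction of $m$ to $L$ is $\doteq\partial_P([P]\res m)$. So it commutes with $\beta$. Every finitely generated extension is a tower of such extensions and of extensions $K(t)/K$. This proves that $V$ is full.

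Finally, $D_{\AAA^1}(S,\Lambda)$ is the category of modules in $\SH(S)$ over the Eilenberg-Mac Lane spectrum of $\Lambda$. This spectrum is connective, so the forgetful functor is t-exact. The heart therefore consists of the $\Lambda$-module objects of $\SH(S)^\heartsuit$.
\end{proof}

\subsection{Imperfect fields}

\begin{The}\label{ThmField}
Let $k$ be any field, and take $\delta=0$ on $\Spec k$. The $\delta$-homotopy t-structure is Morel's homotopy t-structure. Its heart is equivalent to the category of Milnor-Witt cycle modules over $k$.
\end{The}
\begin{proof}
Morel's non-negative part is generated by the spectra $\Sigma^\infty_+Y\otimes\Gm^q$ with $Y$ smooth, and his t-structure is detected by homotopy sheaves \cite[\S2.1]{Hoy15}. By Proposition \ref{PropConn}, these generators are pointwise connective.

Conversely, let $\EE$ be pointwise connective, and let $\EE'$ be its part in degrees $\leq-1$ for Morel's t-structure. Then $\EE'$ is pointwise connective, being a cofibre of such objects. The generic point $v$ of a smooth scheme has $e(v)=0$. So, in every weight, the stalk of $\EE'$ at $v$ is both $0$-connective and $(-1)$-truncated, hence zero. Homotopy sheaves inject into their generic stalks \cite{Mor05}, so $\EE'=0$. The two t-structures agree, and Theorem \ref{ThmMain} applies.
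\end{proof}

\subsection{Optimality}

If $S$ is noetherian, the spectra $\EE_q(x)$ are defined without reference to $\delta$, by taking for $Z$ the closure of $x$.

\begin{The}\label{ThmOpt}
Let $S$ be noetherian and let $\delta:S\to\ZZ$ be any function. The two pointwise conditions of Theorem \ref{ThmT} define a t-structure on $\SH(S)$ if and only if $\delta$ decreases strictly along specializations, that is, if and only if it is a perversity.
\end{The}
\begin{proof}
Sufficiency follows from Example \ref{ExPerv}(1) and Theorem \ref{ThmT}. For necessity, it is enough to consider an immediate specialization $s'$ of a point $s$. Let $i:Z\to S$ be the reduced closure of $s$. Then $\OO=\OO_{Z,s'}$ is a one-dimensional local domain, with fraction field $K=\kappa(s)$.

Put $\EE=i_*\mathbf{KGL}_Z[\delta(s)-1]$. The spectrum $\mathbf{KGL}$ represents homotopy K-theory \cite{Cis13}, so there is a cofibre sequence
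\[
\EE_0(s')\to KH(\OO)[\delta(s)-1]\to KH(K)[\delta(s)-1]=\EE_0(s).
\]
The map $KH_1(\OO)\to K^\times$ is not surjective, since it factors through the units of a discrete valuation ring of $K$ dominating $\OO$. So some $a\in\pi_{\delta(s)}\EE_0(s)$ has a non-zero boundary in $\pi_{\delta(s)-1}\EE_0(s')$.

Assume that the pointwise conditions define a t-structure. Then $(\tau_{\leq-1}\EE)_0(s)$ is $(\delta(s)-1)$-truncated, so $a$ lifts to $\tau_{\geq0}\EE$. The boundary of the lift is a non-zero element of $\pi_{\delta(s)-1}(\tau_{\geq0}\EE)_0(s')$. This spectrum is $\delta(s')$-connective, so $\delta(s')\leq\delta(s)-1$.
\end{proof}

\end{document}
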